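\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{paralist}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\begin{document}
\title{Highly Non-Separating Ears:\\ A Proof of Lov\'asz's Path Removal Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tutte proved in 1963 that every edge of a $3$-connected graph lies on an induced cycle whose deletion leaves a connected graph. Such cycles start non-separating ear decompositions, also known as Mondshein sequences. In 1975, Lov\'asz conjectured that a corresponding statement holds for every connectivity: for each $k$, any two vertices of a sufficiently connected graph are joined by a path whose vertices can be deleted such that a $k$-connected graph remains. This was known only for $k \leq 2$.

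We prove the conjecture for all $k$. The proof uses Kakutani's fixed point theorem to turn a counterexample into a system of vertex lengths and locally sparse separators, and then shows that no highly connected graph has such a system. We obtain that a $k$-connected graph remains after deleting
\begin{compactitem}
\item[--] a suitable induced path between two prescribed vertices of a $2^{O(k^{27})}$-connected graph,
\item[--] a suitable induced cycle that passes through a prescribed edge and avoids $k$ prescribed vertices, under the same assumption,
\item[--] a suitable subdivision of any fixed multigraph with prescribed branch vertices, if the connectivity is large enough; this settles a conjecture of Kawarabayashi and Ozeki.
\end{compactitem}
\end{abstract}

\section{Introduction}
A Mondshein sequence, or $(2,1)$-order, builds a $3$-connected graph ear by ear such that the vertices not yet reached always induce a connected graph~\cite{Mondshein,CM}. Schmidt~\cite{Schmidt} related these sequences to canonical orderings, computed them in linear time and derived linear-time algorithms for independent spanning trees and graph partitioning. Their first ear is a cycle $P_0$ through a prescribed edge such that $G-V(P_0)$ is connected, and its existence goes back to Tutte~\cite{Tutte}. A counterpart for $4$-connected graphs, in which the remainder is essentially $2$-connected, is due to Curran, Lee and Yu~\cite{CLY}.

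Any attempt to keep the remainder more than $2$-connected meets a well-known obstacle: even the existence of the first ear is an open problem.

\begin{conjecture}[Path Removal Conjecture, Lov\'asz~\cite{Lovasz}]
For every $k$, there is a least integer $g(k)$ such that any two vertices of a $g(k)$-connected graph $G$ are joined by a path $P$ for which $G-V(P)$ is $k$-connected.
\end{conjecture}

Tutte's theorem gives $g(1)=3$. Kriesell~\cite{Kriesell} and Chen, Gould and Yu~\cite{CGY} proved $g(2)=5$; see also~\cite{KLY}. The conjecture has been open for every $k \geq 3$ (we refer to~\cite{LN} for a recent account). Two relaxations are known for all $k$. Thomassen~\cite{Thomassen} showed that every $(k+3)$-connected graph has \emph{some} cycle whose deletion leaves a $k$-connected graph; here, no edge can be prescribed. Kawarabayashi, Lee, Reed and Wollan~\cite{KLRW} showed that connectivity $O(k^4)$ suffices if only the \emph{edges} of an induced path are deleted. Variants with several paths or with vertices to be avoided are known when the remainder is to be connected or $2$-connected~\cite{KO,DLXY}.

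We prove the conjecture with $g(k) \leq 2^{O(k^{27})}$. We have not tried to optimize this bound, and the proof does not provide an efficient algorithm. Its only external ingredient is Kakutani's fixed point theorem. One of its ideas is classical, namely to cut a graph along separators while keeping the boundary of the remaining piece small. This is how highly connected subgraphs are found by Mader~\cite{Mader} and by Penev, Thomass\'e and Trotignon~\cite{PTT}, and a result of this kind is also used in~\cite{KLRW}. The separators in our setting may be arbitrarily large, as they may contain most of a path. We will choose vertex lengths for which they become small \emph{locally}.

Section~\ref{sec:general} states the main theorem and reduces it to our main technical lemma, the Wall Lemma. Section~\ref{sec:wall} proves this lemma. Section~\ref{sec:app} derives the conjecture and two further applications.

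\section{Preliminaries}
Graphs are finite and simple. For a vertex set $Y$ of a graph $G=(V,E)$, let $N(Y)$ be the set of vertices outside $Y$ that have a neighbor in $Y$. A \emph{separation} is a partition $(A,Q,B)$ of $V$ such that its \emph{sides} $A$ and $B$ are non-empty and not joined by any edge.

\begin{definition}
A \emph{layout} of $G$ assigns a real interval $I(v)=[a(v),b(v)]$ to every vertex $v$ such that the intervals of adjacent vertices intersect. The \emph{length} of $v$ is $\ell(v):=b(v)-a(v)\geq 0$. Two vertices $u$ and $v$ \emph{overlap} if $a(u)<b(v)$ and $a(v)<b(u)$. A vertex $v$ is \emph{within $r$ of} a point $h\in\mathbb{R}$ if $I(v)$ intersects $[h-r,h+r]$.
\end{definition}

\begin{definition}
Let a layout and an integer $\kappa$ be given. A \emph{wall} for a vertex $z$ is a separation $(A,Q,B)$ with $z \in Q$ such that
\begin{compactenum}
\item[(W1)] $z$ has a neighbor in each side,
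\item[(W2)] after deleting at most $\kappa$ vertices from $Q$, the remaining ones are pairwise non-overlapping and have length at least $\ell(z)$, and
\item[(W3)] every vertex of $Q-z$ that overlaps $z$ has length at least $2\ell(z)$.
\end{compactenum}
\end{definition}

Of any pairwise non-overlapping intervals of positive length that intersect $[h-r,h+r]$, all but two are contained in it. Hence, walls are sparse in the following sense.

\begin{observation}\label{obs:sparse}
Let $(A,Q,B)$ be a wall for $z$ and let $\sigma>0$. At most $\kappa+2+2r/\sigma$ vertices of $Q$ are within $r$ of a given point and have length at least $\sigma$. If $\ell(z)\geq\sigma$, this bound holds without the restriction on their length.
\end{observation}

\begin{theorem}[Kakutani~\cite{Kakutani}]\label{thm:kakutani}
Let $\Delta$ be a simplex and let $F$ assign a non-empty convex set $F(\ell)\subseteq\Delta$ to every $\ell\in\Delta$. If $\{(\ell,\ell') : \ell'\in F(\ell)\}$ is closed, then $\ell\in F(\ell)$ for some $\ell\in\Delta$.
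\end{theorem}

\section{Generalizing Non-Separating Ears}\label{sec:general}
We state the main theorem for the inner vertices of an ear with endpoints $s$ and $t$. As in a Mondshein sequence, some vertices may be specified that the ear has to avoid. This form can be applied repeatedly.

\begin{theorem}\label{thm:main}
There is a function $f(k)=2^{O(k^{27})}$ with the following property. Let $G$ be an $f(k)$-connected graph, let $U$ be a set of at most $k$ vertices and let $s,t\in U$ be distinct. Then $G-U$ contains an induced path $P=v_1\ldots v_p$, $p\geq1$, such that $v_1$ is the only neighbor of $s$ in $P$, $v_p$ is the only neighbor of $t$ in $P$, and $G-V(P)$ is $k$-connected.
\end{theorem}

We deduce it from a statement that does not mention paths.

\begin{lemma}[Wall Lemma]\label{lem:wall}
There is a constant $\kappa_0$ such that the following holds for all $\kappa\geq\kappa_0$. Let $G$ be a $2^{\kappa^{27}}$-connected graph with a layout and let $U$ be a set of at most $\kappa$ vertices. If $V-U$ contains a vertex of positive length, it contains a vertex of positive length that has no wall.
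\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa:=\max\{4k,\kappa_0\}$ and $f(k):=2^{\kappa^{27}}$, and assume that the desired path does not exist. Let $\Delta$ be the simplex of all functions $\ell\colon V-U\to[0,1]$ with sum $1$.

Every $\ell\in\Delta$ defines a layout as follows. For $v\notin U$, let $a(v)$ be the minimum, over all paths in $G-U$ from a neighbor of $s$ to $v$, of the sum of $\ell$ over the vertices of the path other than $v$. Set $b(v):=a(v)+\ell(v)\leq1$. For $u\in U$, set $I(u):=[0,1]$. This is a layout, since $a(v)\leq b(v')$ and $a(v')\leq b(v)$ for every edge $vv'$. It depends continuously on $\ell$.

We claim that, for every $\ell\in\Delta$, some vertex outside $U$ has a wall. Among the paths in $G-U$ from a neighbor of $s$ to a neighbor of $t$, let $P=v_1\ldots v_p$ minimize the sum of $\ell$ and, subject to this, the number of vertices. Then $P$ is induced, $v_1$ and $v_p$ are its only neighbors of $s$ and $t$, respectively, and $a(v_{i+1})=b(v_i)$ for all $i<p$. In particular, no two vertices of $P$ overlap. The graph $G-V(P)$ contains all but one neighbor of $s$ and is, by assumption, not $k$-connected. Thus, there is a set $S$ of fewer than $k$ vertices such that $G-V(P)-S$ is disconnected. Let $Q$ be an inclusion-minimal subset of $V(P)\cup S$ such that $G-Q$ is disconnected, and let $(A,Q,B)$ be a separation. By minimality, every vertex of $Q$ has a neighbor in each side.

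Say that $y\in Q-V(P)$ \emph{spoils} $z\in Q\cap V(P)$ if $y$ overlaps $z$ and has length less than $2\ell(z)$. Each $y$ spoils at most three vertices: among four of them, the middle two would have their intervals in $I(y)$ and a total length larger than that of $y$. Since $|Q|\geq f(k)>4k$, some vertex of $Q\cap V(P)$ is not spoiled; let $z$ be a shortest one. Then (W1) and (W3) hold for $z$, and (W2) follows by deleting $Q-V(P)$ and the spoiled vertices. This proves the claim.

For $z\notin U$, let $\Delta_z$ be the set of all $\ell\in\Delta$ for which $z$ has a wall. This set is closed, because there are only finitely many choices for the separation and the vertices deleted in (W2), and because non-overlapping is a closed condition. Let $F(\ell)$ be the face of $\Delta$ that is spanned by the unit vectors of all $z$ with $\ell\in\Delta_z$. By the claim, $F(\ell)\neq\emptyset$, and $F$ has a closed graph, as the sets $\Delta_z$ are closed. Theorem~\ref{thm:kakutani} gives an $\ell\in F(\ell)$. In its layout, every vertex of positive length outside $U$ has a wall, and there is such a vertex. This contradicts the Wall Lemma.
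\end{proof}

\section{Proving the Wall Lemma}\label{sec:wall}
Let $K:=2^{\kappa^{27}}$ and assume to the contrary that every vertex $z\notin U$ of positive length has a wall. We fix one and denote its separator by $Q_z$. We use the constants
\[
\Lambda:=\kappa^2,\quad M:=\kappa^3,\quad q:=20\kappa^5,\quad \mu:=\kappa^8,\quad L:=\kappa^{20},\quad J:=\kappa^{24},\quad \rho:=\kappa^{27}.
\]
All numerical inequalities below hold once $\kappa$ exceeds an absolute constant, which we take as $\kappa_0$.

The outline is as follows. We zoom into the layout, passing to sets of ever shorter vertices that have few neighbors near the point of view. If only vertices of length zero are left, these neighbors contradict the connectivity of $G$. The number of scales is unbounded, so the bound on the number of neighbors has to be reproduced without any loss. Discarding the long vertices turns them into new neighbors, and we have to pay for these. If the current set misses one side of the wall of a long vertex $z$, then $z$ replaces its own neighbor in that side. Otherwise, we cut along the wall and get rid of many neighbors at once.

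The proof has four parts. We first choose a minimal set with few neighbors and derive rough estimates from its minimality. Second, we cut this set along walls. Third, we show that few of these cuts affect any given point. Finally, we find a smaller set with few neighbors.

\paragraph{Light and flat sets:}
Let $Y\subseteq V$ and $u\in N(Y)$. A \emph{contact} of $u$ with $Y$ is a point of $I(u)\cap I(v)$ for a neighbor $v\in Y$ of $u$. For a scale $\lambda>0$ and a point $h$, the \emph{$(\lambda,h)$-weight} of $u$ with respect to $Y$ is
\[
\min\{1,\,2^{1-d/(\Lambda\lambda)}\},
\]
where $d$ is the distance from $h$ to the closest contact of $u$ with $Y$. Let $\Phi_{\lambda,h}(Y)$ be the sum of these weights over all $u\in N(Y)$. Note that a vertex with a contact at distance at most $\Lambda\lambda$ from $h$ has weight $1$.

\begin{lemma}\label{lem:basic}
The weights have the following properties.
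\begin{compactenum}[(a)]
\item Decreasing $\lambda$ does not increase any weight. Moving $h$ by $r$ changes each weight by a factor of at most $2^{r/(\Lambda\lambda)}$.
\item If $Y'\subseteq Y$, no vertex of $N(Y')\cap N(Y)$ has a larger weight for $Y'$ than for $Y$.
\item Let $(A,Q,B)$ be a wall for a vertex of length more than $\lambda/M$. For every $Y$, the vertices of $Q$ contribute at most $q$ to $\Phi(Y):=\Phi_{\lambda,h}(Y)$. Moreover, $\Phi(Y\cap A)\leq\Phi(Y)+q$ and $\Phi(Y\cap A)+\Phi(Y\cap B)\leq\Phi(Y)+2q$.
\end{compactenum}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from the definition. In (c), apart from the $\kappa$ vertices deleted in (W2), at most $2+2j\Lambda M$ vertices of $Q$ are within $j\Lambda\lambda$ of $h$. Hence, $Q$ contributes at most
$\kappa+\sum_{j\geq1}2^{2-j}(2+2j\Lambda M)=\kappa+8+16\Lambda M\leq q$.
The two inequalities follow from (b), $N(Y\cap A)\subseteq Q\cup(N(Y)\cap A)$ and the same inclusion for $B$.
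\end{proof}

\begin{definition}
A \emph{frame} of a set $Y\subseteq V-U$ is a pair $(\lambda,h)$ with $\lambda>0$ such that all vertices of $Y$ have length at most $\lambda$ and $h\in I(y)$ for some $y\in Y$. The set $Y$ is \emph{light} if it has a frame with $\Phi_{\lambda,h}(Y)\leq L$. It is \emph{flat} if it has a frame $(\lambda,h)$ such that
\begin{compactenum}
\item[(F1)] $\Phi_{\lambda,h'}(Y)<J+1$ for all $h'\in[h-\rho\lambda,h+\rho\lambda]$, and
\item[(F2)] every vertex of $N(Y)$ with a contact in $[h-\rho\lambda,h+\rho\lambda]$ has length at least $\lambda$.
\end{compactenum}
\end{definition}

The set $V-U$ is light, since it has at most $\kappa$ neighbors. From now on, let $X$ be an inclusion-minimal set that is light or flat. Let $(\lambda,h)$ be a frame that shows that $X$ is light or, if $X$ is not light, that $X$ is flat. Let $x\in X$ satisfy $h\in I(x)$.

Suppose that all vertices of $X$ have length zero. Then every vertex of the component $C$ of $G[X]$ that contains $x$ has the interval $\{h\}$. Every vertex of $N(C)\subseteq N(X)$ has therefore weight $1$, which gives $|N(C)|\leq J<K$ and thus $V=C\cup N(C)$. Hence, all intervals contain $h$. By Observation~\ref{obs:sparse}, the separator $Q_z$ of any vertex $z\notin U$ of positive length has at most $\kappa+2<K$ vertices, a contradiction.

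We may therefore decrease $\lambda$ to the largest length in $X$; this preserves the defining conditions. After shifting and scaling the layout, we have $(\lambda,h)=(1,0)$, and $X$ contains a vertex $z_0$ of length $1$. The symbols $\lambda$ and $h$ are now free again.

The minimality of $X$ limits the number of long vertices near any point. The induction in the next proof is modeled on Mader's~\cite{Mader}.

\begin{lemma}\label{lem:density}
Let all vertices of $Y\subseteq X$ have length at most $\lambda$, and let $h \in \mathbb{R}$. Then at most $\kappa^4\Phi_{\lambda,h}(Y)$ vertices of $Y$ have length more than $\lambda/M$ and are within $\lambda$ of $h$.
\end{lemma}
\begin{proof}
Let $\Gamma(Y)$ be the set of these vertices, $\Phi:=\Phi_{\lambda,h}$ and $\gamma:=\kappa+2+2M$. By Observation~\ref{obs:sparse}, $|Q_z\cap\Gamma(Y)|\leq\gamma$ for all $z\in\Gamma(Y)$. As $2\gamma\leq\kappa^4$, it suffices to prove by induction on $|Y|$ that
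\[
|\Gamma(Y)|\leq\max\{\gamma\,\Phi(Y),\ 2\gamma\,(\Phi(Y)-3q)\}.
\]

Suppose first that, for some $z\in\Gamma(Y)$, both sides $A$ and $B$ of its wall contain a vertex of $Y$ within $2\lambda$ of $h$. The sets $Y\cap A$ and $Y\cap B$ are proper subsets of $X$ and thus not light. Each has a frame $(\lambda,h')$ with $|h'-h|\leq2\lambda$. By Lemma~\ref{lem:basic}(a), $\Phi(Y\cap A)$ and $\Phi(Y\cap B)$ exceed $L/2\geq6q$, so for both sets the maximum is attained by its second term. Induction and Lemma~\ref{lem:basic}(c) give
\[
|\Gamma(Y)|\leq2\gamma\,(\Phi(Y)+2q-6q)+\gamma\leq2\gamma\,(\Phi(Y)-3q).
\]

Otherwise, the wall of every $z\in\Gamma(Y)$ has a side that contains no vertex of $Y$ within $2\lambda$ of $h$. Assign $z$ to a neighbor $u$ in this side. Since $I(z)\subseteq[h-2\lambda,h+2\lambda]$, the vertex $u$ lies in $N(Y)$ and has weight $1$. All neighbors of $u$ in $\Gamma(Y)$ lie in $Q_z$, so at most $\gamma$ vertices are assigned to $u$. Hence, $|\Gamma(Y)|\leq\gamma\,\Phi(Y)$.
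\end{proof}

Consequently, distant neighbors become negligible when we pass to the next scale.

\begin{lemma}\label{lem:zoom}
Let $Y$, $\lambda$ and $h$ be as in Lemma~\ref{lem:density}, and let $Y'$ consist of the vertices of $Y$ of length at most $\lambda/M$. The vertices of $N(Y')$ that have no contact with $Y'$ in $[h-\lambda,h+\lambda]$ contribute at most $2^{-\kappa/2}\Phi_{\lambda,h}(Y)$ to $\Phi_{\lambda/M,h}(Y')$. Moreover, $\Phi_{\lambda/M,h}(Y')\leq\kappa^5\Phi_{\lambda,h}(Y)$.
\end{lemma}
\begin{proof}
We have $N(Y')\subseteq N(Y)\cup(Y-Y')$. By Lemmas~\ref{lem:density} and~\ref{lem:basic}(a), for every integer $j$, at most
\[
(1+\kappa^4)\,\Phi_{\lambda,h+j\lambda}(Y)\leq(1+\kappa^4)\,2^{|j|}\,\Phi_{\lambda,h}(Y)
\]
vertices of $N(Y')$ have a contact with $Y'$ at distance at most $\lambda$ from $h+j\lambda$. If the distance from $h$ to the closest contact of a vertex lies in $(j\lambda,(j+1)\lambda]$ for some $j\geq1$, the vertex is counted for $j$ or $-j$, and its $(\lambda/M,h)$-weight is at most $2^{1-j\kappa}$. The first claim follows from
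$\sum_{j\geq1}2^{1-j\kappa}\cdot2(1+\kappa^4)2^{j}\leq2^{-\kappa/2}$.
Adding the count for $j=0$ gives the second.
\end{proof}

\paragraph{Of steps and parents:}
Let $T:=20$ if $X$ is light and $T:=\kappa^{26}$ otherwise, and let $R:=10T+10$. For all $|h|\leq R$, Lemma~\ref{lem:basic}(a) and (F1) give
\begin{equation}\label{eq:start}
\Phi_{1,h}(X)<J+1,\qquad\text{and even }\Phi_{1,h}(X)\leq2L\text{ if $X$ is light.}
\end{equation}
We call the vertices of $N(X)$ \emph{old}. For $C\subseteq V$, let $\omega_h(C)$ be the contribution of the old vertices in $C$ to $\Phi_{1,h}(X)$.

Let $\lambda_i:=M^{-i}$. A vertex $z$ has \emph{class} $i$ if $\lambda_{i+1}<\ell(z)\leq\lambda_i$. A \emph{candidate} is a vertex of $X$ that is within $R$ of $0$ and has a class less than $T$. A vertex is \emph{plain} if it lies in $X$, has length at most $\lambda_T$ and is not contained in $Q_z$ for any candidate $z$.

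\begin{lemma}\label{lem:plain}
Fewer than $K$ vertices are either old with a contact with $X$ in $[-R,R]$ or non-plain vertices of $X$ within $R$ of $0$. In particular, every vertex of $X$ within $R-1$ of $0$ has a plain neighbor.
\end{lemma}
\begin{proof}
Let $X_i$ consist of the vertices of $X$ of length at most $\lambda_i$. By~\eqref{eq:start} and Lemma~\ref{lem:zoom}, we have $\Phi_{\lambda_i,h}(X_i)\leq\kappa^{5i}(J+1)$ for $|h|\leq R$. Cover $[-R,R]$ by $RM^i$ intervals of length $2\lambda_i$ and apply Lemma~\ref{lem:density} to their midpoints. Summing over $i<T$ shows that there are at most $TR(J+1)\kappa^{8T}$ candidates. For each candidate $z$, at most $\kappa+2+2RM^T$ vertices of $Q_z$ are within $R$ of $0$. By~\eqref{eq:start}, at most $R(J+1)$ old vertices have a contact in $[-R,R]$. As $T\leq\kappa^{26}$, the total is at most $\kappa^{14\kappa^{26}}<K$. The second claim follows, since every vertex has degree at least $K$.
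\end{proof}

Fix a plain neighbor $x^*$ of $x$. Starting with $Y:=X$, we shrink $Y$ in \emph{rounds} $i=0,\ldots,T-1$. In round $i$, we perform the following \emph{step} as long as $Y$ contains a candidate $z$ of class $i$ such that $Y$ intersects both sides of the wall of $z$.
\begin{quote}
Call this step $e$, and write the wall of $z$ as $(A_e,Q_e,B_e)$ with $x^*\in A_e$. Let $D_e:=Y\cap B_e$ and delete $D_e\cup N(D_e)$ from $Y$.
\end{quote}
Every step deletes at least one vertex, and it deletes only vertices of $B_e\cup Q_e$. Let $Y_0:=X$, and let $Y_{i+1}$ be the set $Y$ at the end of round $i$.

For every candidate $z\in Y_{i+1}$ of class $i$, one side of its wall is disjoint from $Y_{i+1}$. By (W1), $z$ has a neighbor $u$ in this side. We fix one, and call $u$ the \emph{parent} of $z$ and $z$ a \emph{child} of $u$. The child \emph{protrudes} if $I(z)\not\subseteq I(u)$.

\begin{lemma}\label{lem:children}
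Let $u$ be any vertex.
\begin{compactenum}[(a)]
\item If $z$ is a child of $u$ of class less than $i$, all neighbors of $u$ in $Y_i$ lie in $Q_z$.
\item The children of $u$ that have class less than $i$ and lie in $Y_i$ are pairwise non-overlapping.
\item The children of $u$ belong to at most $\kappa+1$ classes, and at most $\kappa+2$ of them protrude.
\end{compactenum}
\end{lemma}
\begin{proof}
Part (a) holds, as $u$ lies in a side of the wall of $z$ that is disjoint from $Y_i$. For two children $z$ and $z'$ as in (b), it gives $z'\in Q_z$ and $z\in Q_{z'}$. If they overlapped, (W3) would imply $\ell(z)\geq2\ell(z')\geq4\ell(z)>0$, which is impossible.

For (c), let $z$ be a child of $u$ of the smallest class, say $i$. By (a), all children of larger class lie in $Q_z$. They are shorter than $z$, so there are at most $\kappa$ of them by (W2). The children of class $i$ are pairwise non-overlapping by (b), and their intervals intersect $I(u)$. Thus, at most two of them protrude.
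\end{proof}

\paragraph{Counting neighbors and steps:}
A step $e$ \emph{touches} a point $c$ if some vertex of $D_e$ is within $5$ of $c$. As all lengths in $X$ are at most $1$, every step that deletes a vertex within $4$ of $c$ touches $c$. For $0\leq i\leq T$, let
\[
W_i(c):=X\cap\bigcap_e A_e\qquad\text{and}\qquad Z_i(c):=\{v\in W_i(c):\ell(v)\leq\lambda_i\},
\]
where $e$ ranges over the steps before round $i$ that touch $c$ (for $i=T$, over all steps that touch $c$). Then
\begin{equation}\label{eq:local}
\text{every vertex of $W_i(c)$ that is within $4$ of $c$ lies in $Y_i$.}
\end{equation}
The next lemma traces almost all neighbors of $Z_i(c)$ back to old vertices.

\begin{lemma}\label{lem:boundary}
Let $1\leq i\leq T$, $|c|\leq10T$ and $|h-c|\leq2$. Suppose that exactly $n\leq\mu$ steps before round $i$ touch $c$. Then $N(Z_i(c))$ can be partitioned into
\begin{compactitem}
\item \emph{far} vertices, whose $(\lambda_i,h)$-weights sum to less than $1$,
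\item at most $15M^2n$ \emph{stray} vertices, and
\item \emph{charged} vertices.
\end{compactitem}
Every charged vertex $v$ has a contact with $Z_i(c)$ at distance at most $\lambda_{i-1}$ from $h$. It is charged to an old vertex $u$ such that either $v=u$, or $v\in W_i(c)\cap Y_i$ is a child of $u$ of class less than $i$. This vertex $u$ lies in $N(W_i(c))$, has a contact with $X$ at distance at most $2$ from $h$, and receives at most $3M$ charges. In particular,
\begin{equation}\label{eq:rough}
\Phi_{\lambda_i,h}(Z_i(c))\leq3M\,\Phi_{1,h}(X)+15M^2\mu+1\leq\kappa^{28}.
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $i$. Call $v\in N(Z_i(c))$ far if it has no contact with $Z_i(c)$ at distance at most $\lambda_{i-1}$ from $h$. The set $Z^+:=Z_{i-1}(c)\cap W_i(c)$ is the intersection of $Z_{i-1}(c)$ with at most $\mu$ sides $A_e$ from round $i-1$. By Lemma~\ref{lem:basic}(c) and~\eqref{eq:rough} for $i-1$ (or~\eqref{eq:start} if $i=1$), we have $\Phi_{\lambda_{i-1},h}(Z^+)\leq\kappa^{28}+\mu q$. Lemma~\ref{lem:zoom}, applied to $Z^+$, bounds the total weight of the far vertices by $2^{-\kappa/2}(\kappa^{28}+\mu q)<1$.

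Call a vertex \emph{new} if, for some step $e$ that touches $c$ and belongs to a round $j<i$, it lies in $Q_e$ and is within $2\lambda_j$ of $h$. By Observation~\ref{obs:sparse}, there are at most $(\kappa+2+4M)n\leq5Mn$ new vertices. We assign every $v\in N(Z_i(c))$ that is not far to an old or a new vertex.

If $v\notin X$, then $v$ is old. If $v\in X-W_i(c)$, then $v\in Q_e$ for one of the $n$ steps, so $v$ is new. In both cases, we assign $v$ to itself. Otherwise, $v\in W_i(c)$ has a class $j'<i$ and is within $3$ of $c$. Hence, $v$ is a candidate, lies in $Y_i$ by~\eqref{eq:local}, and has a parent $u$, to which we assign $v$. All points of $I(u)\cap I(v)$ have distance at most $2\lambda_{j'}\leq 2$ from $h$. If $u$ is not old, it was deleted in a step $e$ of some round $j\leq j'$. This step touches $c$, as $u$ is within $4$ of $c$. Since the neighbor $v$ of $u$ survived $e$, we have $u\notin D_e$ and thus $u\in Q_e$. Hence, $u$ is new.

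The children that are assigned to a fixed vertex $u$ are pairwise non-overlapping by Lemma~\ref{lem:children}(b), longer than $\lambda_i$ and within $\lambda_{i-1}$ of $h$. Thus, at most $1+(2+2M)\leq3M$ vertices are assigned to $u$. We call a vertex charged if it is assigned to an old vertex, and stray if it is assigned to any other vertex. An old vertex that receives a charge contributes $1$ to $\Phi_{1,h}(X)$, which gives~\eqref{eq:rough}.
\end{proof}

No proper subset of $X$ is light, so the part that a step cuts off has many neighbors. Lemma~\ref{lem:boundary} traces them back to old vertices, and these are soon used up.

\begin{lemma}\label{lem:steps}
The steps have the following properties.
\begin{compactenum}[(a)]
\item For $0\leq i\leq T$ and $|c|\leq10(T-i)$, at most $\mu$ steps before round $i$ touch $c$.
\item If $X$ is not light and $e$ is the first step that touches $0$, then $\omega_0(B_e)\geq\kappa^{16}$.
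\end{compactenum}
\end{lemma}
\begin{proof}
Part (a) is trivial for $i=0$. Assume that it holds for $0,\ldots,i$, where $i<T$, and let $|c|\leq10(T-i-1)$. Let $e_1,e_2,\ldots$ be the steps of the rounds $0,\ldots,i$ that touch $c$, in the order in which they are performed. For every $n\leq\mu+1$ such that $e_n$ exists, set
\[
C_n:=A_{e_1}\cap\cdots\cap A_{e_{n-1}}\cap B_{e_n}\qquad\text{and}\qquad Q^*_n:=Q_{e_1}\cup\cdots\cup Q_{e_n}.
\]
The sets $C_n$ are pairwise disjoint, and $N(C_n)\subseteq Q^*_n$. Let $\beta_n$ be the number of protruding children in $C_n$ whose parent is old, lies in $Q^*_n$ and has a contact with $X$ in $[c-8,c+8]$. We claim that
\begin{equation}\label{eq:heavy}
6M\,\omega_c(C_n)+\beta_n>L/2.
\end{equation}

Let $j\leq i$ be the round of $e_n$. Choose $y\in D_{e_n}$ within $5$ of $c$, a plain neighbor $y^*$ of $y$ and a point $h\in I(y)\cap I(y^*)$. Then $|h-c|\leq6$ and hence $|h|\leq10(T-j)$. The vertex $y^*$ is in no set $Q_e$. It is also in no set $D_e$ of a step $e$ before $e_n$, since $y$ survived these steps. Thus, $y^*$ survived them as well and lies in all their sides $A_e$. As a neighbor of $y$, it lies in $B_{e_n}$. Therefore, $Z':=Z_j(h)\cap C_n$ contains $y^*$ and has the frame $(\lambda_j,h)$. It does not contain the candidate of step $e_n$, so it is not light and $\Phi_{\lambda_j,h}(Z')>L$.

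We now bound $\Phi_{\lambda_j,h}(Z')$ from above. By Lemma~\ref{lem:basic}(c), the vertices of $Q^*_n$ contribute at most $nq$. Every other vertex of $N(Z')$ lies in $C_n\cap N(Z_j(h))$, and its weight is at most its weight for $Z_j(h)$. If $j=0$, then $Z_j(h)=X$, and these vertices contribute at most $\omega_h(C_n)$.

If $j\geq1$, the induction hypothesis allows us to apply Lemma~\ref{lem:boundary} to $Z_j(h)$ and the point $h$. The far and stray vertices contribute at most $1+15M^2\mu$. A charged vertex $v\in C_n$ is charged to some old vertex $u\in C_n\cup Q^*_n$, and there are three cases.
\begin{compactenum}[(1)]
\item $u\in C_n$. There are at most $3M\omega_h(C_n)$ such vertices $v$.
\item $u\in Q^*_n$ and its child $v$ protrudes. There are at most $\beta_n$ such vertices $v$.
\item $u\in Q^*_n$ and its child $v$ does not protrude. Then $u$ is within $\lambda_{j-1}$ of $h$. By Observation~\ref{obs:sparse}, there are at most $(\kappa+2+2M^2)n\leq3M^2n$ such vertices $u$, and thus at most $9M^3n$ such vertices $v$.
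\end{compactenum}
For every $j$, we conclude that
\[
L<(nq+1+15M^2\mu+9M^3n)+3M\omega_h(C_n)+\beta_n.
\]
The term in parentheses is at most $L/2$, and $\omega_h(C_n)\leq2\omega_c(C_n)$ by Lemma~\ref{lem:basic}(a). This proves~\eqref{eq:heavy}.

Since the sets $C_n$ are disjoint, \eqref{eq:start} gives $\sum_n\omega_c(C_n)\leq J+1$. It also shows that at most $J$ old vertices have a contact in $[c-8,c+8]$, so $\sum_n\beta_n\leq(\kappa+2)J$ by Lemma~\ref{lem:children}(c). If $e_{\mu+1}$ existed, summing~\eqref{eq:heavy} would give $(\mu+1)L/2<(6M+\kappa+2)(J+1)$. The left side exceeds $\kappa^{28}/2$ and the right side is at most $7\kappa^{27}$. This contradiction proves (a).

For (b), we use~\eqref{eq:heavy} with $i=T-1$, $c=0$ and $n=1$. Since $X$ is flat, (F2) implies that every old vertex with a contact in $[-8,8]$ has length at least $1$. By Observation~\ref{obs:sparse}, at most $\kappa+18$ of them lie in $Q_e$. Hence, $\beta_1\leq(\kappa+18)(\kappa+2)$ and $\omega_0(B_e)>(L/2-\beta_1)/(6M)\geq\kappa^{16}$.
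\end{proof}

\paragraph{Finding a smaller flat set:}
If $X$ is light, we can afford the factor $3M$ in~\eqref{eq:rough}. Otherwise, we have to remove it. We do so by choosing a scale and a point at which every old vertex receives at most one charge.

Let $O$ be the set of old vertices that have a contact with $X$ in $[-4,4]$. Each of them contributes $1$ to $\Phi_{1,0}(X)$, so $|O|\leq J$. If $X$ is light, let $j:=0$. Otherwise, choose $0\leq j\leq T-20$ such that no vertex of $O$ has a child in the classes $j,\ldots,j+19$. This is possible by Lemma~\ref{lem:children}(c), as $T\geq20((\kappa+1)J+1)$. In both cases, let
\[
i:=j+20,\qquad W:=W_i(0)\qquad\text{and}\qquad Z:=Z_i(0).
\]
The set $Z$ contains $x^*$ but not $z_0$. We will show that $Z$ is flat, which contradicts the minimality of $X$.

First, we use the connectivity of $G$ to get a large supply of points. Let $C$ be the component of $G[Z]$ that contains $x^*$. The union $H$ of its intervals is an interval that intersects $[-1,1]$. Suppose that $H\subseteq[-2,2]$. Every vertex of $N(C)$ is old, longer than $\lambda_i$ or contained in some $Q_e$, and is therefore not plain. Lemma~\ref{lem:plain} gives $|N(C)|<K$ and thus $V=C\cup N(C)$. Then all vertices are within $2$ of $0$, and Observation~\ref{obs:sparse} yields $|Q_{z_0}|\leq\kappa+6<K$, a contradiction. Hence, $H\cap[-2,2]$ has length at least $1$.

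We call the following vertices \emph{special}:
\begin{compactenum}[(1)]
\item the vertices of $O$,
\item for every step $e$ before round $i$ that touches $0$, the vertices of $Q_e$ of length less than $\lambda_i$, and
\item for every $u\in O$ that has a child of class less than $j$, the neighbors of $u$ in $Y_i$ that are within $3$ of $0$.
\end{compactenum}
By (W2) and Lemma~\ref{lem:steps}(a), there are at most $\kappa\mu$ vertices of type (2). By Lemma~\ref{lem:children}(a) and Observation~\ref{obs:sparse}, there are at most $(\kappa+2+6/\lambda_j)J$ vertices of type (3). The endpoints of the intervals of all special vertices, together with $\pm2$, are thus at most $\kappa^{26}/\lambda_j$ points. Since
\[
4\rho\lambda_i\cdot\kappa^{26}/\lambda_j=4\kappa^{53}/M^{20}<1,
\]
there is a point $h^*\in H\cap[-2,2]$ such that $H^*:=[h^*-2\rho\lambda_i,h^*+2\rho\lambda_i]$ contains none of them. In other words, $H^*\subseteq[-2,2]$, and the interval of a special vertex either contains $H^*$ or is disjoint from it. The pair $(\lambda_i,h^*)$ is a frame of $Z$, and it remains to verify (F1) and (F2) for it.

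For (F2), suppose that $v\in N(Z)$ has a contact with $Z$ in $H^*$ and is shorter than $\lambda_i$. Then $v\notin W$, so $v$ is special of type (1) or (2). Thus, $I(v)\supseteq H^*$, which contradicts $\ell(v)<\lambda_i$.

For (F1), let $|h-h^*|\leq\rho\lambda_i$. By Lemma~\ref{lem:steps}(a), we can apply Lemma~\ref{lem:boundary} with $c=0$. If $X$ is light, \eqref{eq:start} and~\eqref{eq:rough} give
\[
\Phi_{\lambda_i,h}(Z)\leq6ML+15M^2\mu+1<J+1,
\]
as desired. So let $X$ be not light.

All charges go to vertices $u\in O\cap N(W)$. We claim that each such $u$ receives at most one charge. This is clear unless a child $z$ of $u$ is charged to it. The class of $z$ is less than $i$ and, by the choice of $j$, even less than $j$. Hence, every neighbor of $u$ in $Y_i$ that is within $\lambda_{i-1}$ of $h$ is special of type (3). Its interval intersects $H^*$, because $\lambda_{i-1}\leq\rho\lambda_i$, and therefore contains $H^*$. It follows that any two such neighbors overlap and that none of them lies in $Z$. By the first fact and Lemma~\ref{lem:children}(b), no second child is charged to $u$. By the second fact and~\eqref{eq:local}, $u$ has no contact with $Z$ at distance at most $\lambda_{i-1}$ from $h$, so $u$ is not charged to itself. This proves the claim.

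If no step before round $i$ touches $0$, there are no stray vertices, and
\[
\Phi_{\lambda_i,h}(Z)<|O|+1\leq J+1.
\]
Otherwise, let $e$ be the first step that touches $0$. As $W\subseteq A_e$, no vertex of $B_e$ lies in $N(W)$. By~\eqref{eq:start} and Lemma~\ref{lem:steps}(b), we have $|O\cap N(W)|\leq\Phi_{1,0}(X)-\omega_0(B_e)<J+1-\kappa^{16}$. Hence,
\[
\Phi_{\lambda_i,h}(Z)<(J+1-\kappa^{16})+15M^2\mu+1<J+1.
\]

Thus, $Z$ is a flat proper subset of $X$. This contradiction proves the Wall Lemma and completes the proof of Theorem~\ref{thm:main}.\hfill$\square$

\section{Applications}\label{sec:app}
Throughout this section, $f$ is the function of Theorem~\ref{thm:main}.

\paragraph{Application 1:} The Path Removal Conjecture\\
We obtain the conjecture with the additional property that the path is induced.

\begin{corollary}
Any two vertices $s$ and $t$ of an $f(k+2)$-connected graph $G$ are joined by an induced path $P$ such that $G-V(P)$ is $k$-connected.
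\end{corollary}
\begin{proof}
If $s$ and $t$ are adjacent, take the edge $st$. Otherwise, apply Theorem~\ref{thm:main} with $k+2$ in place of $k$ and $U=\{s,t\}$, and add $s$ and $t$ to the path. Deleting these two vertices decreases the connectivity of the remainder by at most two.
\end{proof}

\paragraph{Application 2:} Cycles Through an Edge and Avoiding Vertices\\
The first ear of an induced Mondshein sequence through $rt$ and avoiding $u$ is an induced cycle that contains $rt$, misses $u$ and has a connected complement~\cite{Schmidt}. Such a cycle exists for every connectivity of the complement.

\begin{corollary}
Let $rt$ be an edge of an $f(k+2)$-connected graph $G$ and let $U'$ be a set of at most $k$ vertices other than $r$ and $t$. Then $G-U'$ contains an induced cycle $C$ through $rt$ such that $G-V(C)$ is $k$-connected.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $k+2$ in place of $k$, $s=r$ and $U=U'\cup\{r,t\}$. The path forms an induced cycle together with $r$ and $t$, and we conclude as before.
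\end{proof}

\paragraph{Application 3:} Non-Separating Linkages and Subdivisions\\
Kawarabayashi and Ozeki~\cite{KO} conjectured that any two vertices of a sufficiently connected graph are joined by $p$ internally disjoint paths whose joint deletion leaves a $k$-connected graph, and they proved this for $k\leq2$. K\"uhn and Osthus~\cite{KuhnOsthus} showed that a sufficiently connected graph contains a subdivision of any fixed graph whose deletion leaves a $k$-connected graph, without control over the branch vertices. The following corollary contains both statements; for the first, let $H$ consist of $p$ parallel edges.

\begin{corollary}
For every loopless multigraph $H$ and every $k$, there is an integer $k'$ with the following property. For every $k'$-connected graph $G$ and every injection $\varphi\colon V(H)\to V(G)$, there is a subdivision $H'$ of $H$ in $G$, in which each $v\in V(H)$ is represented by $\varphi(v)$, such that $G-V(H')$ is $k$-connected.
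\end{corollary}
\begin{proof}
Let $U:=\varphi(V(H))$, $k_0:=k+|U|$, $k_{i+1}:=f(k_i)$ and $k':=k_{|E(H)|}$. We treat the edges of $H$ one after another. When $i+1$ edges are left, the current graph is $k_{i+1}$-connected and contains $U$. For the next edge $vw$, we apply Theorem~\ref{thm:main} to the current graph with $k_i$, $s=\varphi(v)$ and $t=\varphi(w)$, and delete the resulting path. At the end, a $k_0$-connected graph that contains $U$ remains. The deleted paths and $U$ form the subdivision $H'$, and deleting $U$ as well leaves a $k$-connected graph.
\end{proof}

\end{document}
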